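\documentclass[a4paper,12pt]{article}

\usepackage{amsfonts,amsthm,amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Oc}{\mathcal{O}}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\re}{Re}

\title{Schatten classes of multiplicative Hankel forms and Nehari's theorem in infinitely many variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\vspace{-12mm}

\begin{abstract}
\noindent
Let $M(b)=(b_{jk})_{j,k\ge1}$ be the multiplicative Hankel matrix of a sequence $(b_n)$. A bounded symbol of $M(b)$ is a bounded function on the infinite dimensional polytorus $\T^\infty$ whose analytic Fourier coefficients correspond to the $b_n$ under Bohr's transform. Helson showed that such a symbol exists whenever $M(b)$ is Hilbert--Schmidt, and Brevig and Perfekt showed that it need not exist for $M(b)$ in the Schatten class $S_p$ with $p>5.738\ldots$. We close the gap: all multiplicative Hankel matrices in $S_p$ have bounded symbols if and only if $p\le4$. For $p=4$ there is a symbol of norm at most $\|M(b)\|_{S_4}$, and there is a continuous one. As consequences we obtain a criterion for $\ell_1$-multipliers of the Hardy space $\Hc_1$ of Dirichlet series which does not require multiplicativity, and a weak factorization of $\Hc_1$ with the optimal exponent $4/3$.
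\end{abstract}

\tableofcontents

\section{Introduction}

Helson proved in \cite{He06} that every Dirichlet polynomial $D=\sum_n a_nn^{-s}$ satisfies
\begin{equation}\label{helson}
\Big(\sum_n\frac{|a_n|^2}{d(n)}\Big)^{1/2}\le \|D\|_{\Hc_1}
=\lim_{T\to\infty}\frac1{2T}\int_{-T}^T|D(it)|\,dt\,,
\end{equation}
where $d(n)$ is the number of divisors of $n$. For polynomials in $2^{-s}$ alone this goes back to Carleman \cite{Ca21} (see also \cite{Vu03}). Helson's interest lay in the dual statement. To a sequence $b=(b_n)$ he attached the multiplicative Hankel matrix
\[
M(b)=(b_{jk})_{j,k\ge1}\,,
\]
whose entries depend only on the product of the indices. Write $S_p$ for the Schatten class of operators with $p$-summable singular values. Since $\|M(b)\|_{S_2}^2=\sum_n d(n)|b_n|^2$, inequality \eqref{helson} says that
\begin{equation}\label{dual}
\Big|\sum_n a_nb_n\Big|\le\|D\|_{\Hc_1}\,\|M(b)\|_{S_2}\,.
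\end{equation}

The meaning of \eqref{dual} is best seen through Bohr's transform. Let $\mathfrak p=(2,3,5,\ldots)$ be the sequence of primes. Writing $n=\mathfrak p^\alpha$ with a finitely supported multi-index $\alpha\in\N_0^{(\N)}$, one identifies
\begin{equation}\label{bohr}
\sum_n b_nn^{-s}\quad\text{with}\quad \varphi=\sum_\alpha c_\alpha z^\alpha\,,\qquad c_\alpha=b_{\mathfrak p^\alpha}\,.
\end{equation}
For $1\le p<\infty$ this identifies the Hardy space $\Hc_p$ of Dirichlet series isometrically with $H_p(\T^\infty)$, the closure of the analytic polynomials in $L_p(\T^\infty)$ (see \cite{Ba02}). The matrix $M(b)$ turns into the Hankel matrix
\[
\Gamma_\varphi=(c_{\alpha+\beta})_{\alpha,\beta}
\]
in infinitely many variables. A function $\psi\in L_1(\T^\infty)$ is called a symbol of $\Gamma_\varphi$ if $\hat\psi(\alpha)=c_\alpha$ for all $\alpha\in\N_0^{(\N)}$. A bounded symbol makes $\Gamma_\varphi$ bounded on $\ell_2$, and in one variable the converse is Nehari's theorem \cite{Ne57}. By the Hahn--Banach theorem, \eqref{dual} means that in infinitely many variables the converse holds at least for Hilbert--Schmidt matrices.

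Helson asked whether it holds for all bounded matrices (see \cite{He06,He10}), and Ortega-Cerd\`a and Seip \cite{OS12} showed that it does not. This leads to the following problem, studied by Brevig and Perfekt \cite{BP15}:
\begin{center}
\emph{For which $p$ does every multiplicative Hankel matrix in $S_p$\\ have a bounded symbol?}
\end{center}
They constructed matrices in $S_p$ without bounded symbol for all
\[
p>p_0=\Big(1-\frac{\log\pi}{\log4}\Big)^{-1}=5.738\ldots\,,
\]
and showed that their construction, which is based on products of linear forms, cannot go below $p_0$. The range $2<p\le p_0$ was left open, and we know of no later result in it. The problem is a quantitative part of the search for a substitute of Nehari's theorem on $\T^\infty$, see \cite[Problem~3.1]{SS16}. Individual non-compact matrices, above all the multiplicative Hilbert matrix, raise questions of a different kind, for which we refer to \cite{BPSSV16,Pe26}.

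The main result of this article, Theorem~\ref{main}, shows that neither $2$ nor $p_0$ is the critical exponent:
\begin{equation}\label{answer}
\text{every $M(b)\in S_p$ has a bounded symbol}\quad\Longleftrightarrow\quad p\le4\,.
\end{equation}
In fact \eqref{dual} remains true, with constant $1$, when $S_2$ is replaced by $S_4$.

The plan of the proof has a parallel in the work of Bayart, Defant, Frerick, Maestre and Sevilla-Peris on $\ell_1$-multipliers of Dirichlet series \cite[Lemmas~2.6 and~2.7]{BDFMS}. They separate the largest indices of a monomial from the remaining ones and measure the two groups in different norms. This lets them avoid the comparison of $L_1$ with $L_2$, which costs a fixed factor for each index. Here we separate the last variable. Helson's argument pushes the remaining variables into a Hilbert space, whereas we keep them inside the $L_1$-norm of one function and the $S_4$-norm of the other. What is left is a mixed norm inequality in one variable (Theorem~\ref{onevar}), in which no constant larger than $1$ can be afforded.

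This inequality does not follow from the tools of \cite{BDFMS}, and its proof is the main new step. It rests on two properties of the quantity $\|\Gamma_\varphi\|_{S_4}^4$: it is M\"obius invariant, and it has an exact mean value property. We combine them with the conformal centering of Hersch \cite{He70} and Douady--Earle \cite{DE86}, and with a small random tilt suggested by Eldan's stochastic localization \cite{El13}. The counterexamples for $p>4$ are random determinants.

Section~2 contains the proof of \eqref{answer}. In Section~3 we translate back to Dirichlet series and obtain results on $\ell_1$-multipliers and on weak factorization in $\Hc_1$.

\section{Hankel forms in infinitely many variables}

Normalized Haar measure on $\T$, $\T^n$ or $\T^\infty$ is denoted by $m$, and $\|\cdot\|_p$ is the corresponding $L_p$-norm. All polynomials are analytic and depend on finitely many variables. For $f=\sum_\alpha f_\alpha z^\alpha$ and $\varphi=\sum_\alpha c_\alpha z^\alpha$ we put $\langle f,\varphi\rangle=\sum_\alpha f_\alpha\overline{c_\alpha}$, whenever this sum converges absolutely. The backward shifts are
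\[
S^{*\gamma}\varphi=\sum_\alpha c_{\alpha+\gamma}z^\alpha\,,\qquad\gamma\in\N_0^{(\N)}\,,
\]
and the same notation is used for vector-valued coefficients. The operator norm of $\Gamma_\varphi$ on $\ell_2$ is written $\|\Gamma_\varphi\|$.

\subsection{Statement of the results}

\begin{theorem}\label{main}\
\begin{enumerate}
\item[(1)] Let $\varphi$ be a formal power series with $\Gamma_\varphi\in S_4$. Then for every polynomial $f$
\begin{equation}\label{mainineq}
|\langle f,\varphi\rangle|\le\|f\|_1\,\|\Gamma_\varphi\|_{S_4}\,.
\end{equation}
The matrix $\Gamma_\varphi$ has a symbol $\psi$ with $\|\psi\|_\infty\le\|\Gamma_\varphi\|_{S_4}$, and it also has a continuous symbol.
\item[(2)] There is a power series $\varphi$ such that $\Gamma_\varphi$ belongs to $S_p$ for every $p>4$, but has no bounded symbol.
\end{enumerate}
\end{theorem}

Part (1) will follow by induction on the number of variables from the next theorem. It is essential that $X$ and $B$ are arbitrary there, since nothing is known about the pairing in the earlier variables except for its norm.

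\begin{theorem}\label{onevar}
Let $X$ be a finite dimensional complex normed space, let $Y$ be a finite dimensional subspace of $L_4(\mu)$ for a $\sigma$-finite measure $\mu$, and let $B$ be a sesquilinear form on $X\times Y$ with $|B(x,y)|\le\|x\|\|y\|$. Then for all polynomials $f=\sum_kf_kw^k$ with values in $X$ and $g=\sum_kg_kw^k$ with values in $Y$
\[
\Big|\sum_kB(f_k,g_k)\Big|\le\int_\T\|f\|\,dm\;\Big(\sum_{j\ge0}\int_\T\|S^{*j}g\|^4\,dm\Big)^{1/4}.
\]
\end{theorem}

\subsection{The probabilistic construction}

We begin with part (2) of Theorem~\ref{main}. Fix $N,L\in\N$. Using $N^2L$ distinct variables $z_{ijl}$, form the $N\times N$ matrix $Z$ with entries
\[
Z_{ij}=\frac1{\sqrt L}\sum_{l=1}^Lz_{ijl}\,,
\]
and consider its normalized determinant and permanent
\[
\Delta_{N,L}=\frac{\det Z}{\sqrt{N!}}\,,\qquad \Pi_{N,L}=\frac{\per Z}{\sqrt{N!}}\,.
\]
The coefficients of $\Pi_{N,L}$ are the moduli of those of $\Delta_{N,L}$.

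\begin{lemma}\label{det}
We have $\|\Delta_{N,L}\|_2=1$ and
\begin{equation}\label{detS}
\|\Gamma_{\Delta_{N,L}}\|_{S_p}^p=\|\Gamma_{\Pi_{N,L}}\|_{S_p}^p=\sum_{k=0}^N\binom Nk^{2-p/2}\,,\qquad 1\le p<\infty\,.
\end{equation}
Moreover, $\lim_{L\to\infty}\|\Delta_{N,L}\|_1\le CN^{-1/8}$ with an absolute constant $C$.
\end{lemma}

\begin{proof}
The $Z_{ij}$ are independent, with mean $0$ and variance $1$. Hence the products of distinct entries form an orthonormal system. It follows that the minors $\det Z_{I,J}$, where $I,J\subset\{1,\ldots,N\}$ and $|I|=|J|$, are mutually orthogonal, with $\|\det Z_{I,J}\|_2^2=|I|!$. (The empty minor is $1$.) In particular $\|\Delta_{N,L}\|_2=1$.

If a polynomial $\varphi=\sum c_\alpha z^\alpha$ has degree at most one in each variable, then
\[
\varphi(z+z')=\sum_{\alpha,\beta}c_{\alpha+\beta}\,z^\alpha z'^{\beta}\,.
\]
So the singular values of $\Gamma_\varphi$ are the Schmidt coefficients of $\varphi(z+z')$ as an element of $H_2\otimes H_2$. Now
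\[
\det(Z+Z')=\sum_{k=0}^N\;\sum_{|I|=|J|=k}\pm\det Z_{I,J}\,\det Z'_{I^c,J^c}\,,
\]
and by the orthogonality of the minors this is, up to normalization, a Schmidt decomposition. Each $k$ therefore contributes $\binom Nk^2$ singular values of $\Gamma_{\Delta_{N,L}}$, all equal to $\sqrt{k!(N-k)!/N!}$. The same argument without the signs applies to the permanent. This gives \eqref{detS}.

As $L\to\infty$, the matrix $Z$ converges in distribution to a matrix $G$ of independent standard complex Gaussian variables. The determinants are bounded in $L_2$, so their first absolute moments converge too. The law of $|\det G|$ is classical \cite{Go63}: it is the product of the distances of each row from the span of the previous ones, and the squares of these distances are independent Gamma variables with parameters $N,N-1,\ldots,1$. Thus, by Stirling's formula,
\[
\lim_{L\to\infty}\|\Delta_{N,L}\|_1=\prod_{k=1}^N\frac{\Gamma(k+\frac12)}{\sqrt k\,\Gamma(k)}
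=\prod_{k=1}^N\Big(1-\frac1{8k}+O(k^{-2})\Big)\le CN^{-1/8}\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}--(2)]
For fixed $p>4$ the sum in \eqref{detS} tends to $2$ as $N\to\infty$. This follows by dominated convergence, because $\binom Nk\ge2^k$ for $k\le N/2$. Hence for each $j$ we can choose first $N_j$ and then $L_j$ so that $\Delta_j=\Delta_{N_j,L_j}$ satisfies
\begin{equation}\label{choice}
\|\Gamma_{\Delta_j}\|_{S_{4+1/j}}\le2\,,\qquad\|\Delta_j\|_1\le4^{-j}\,.
\end{equation}
We take the $\Delta_j$ in mutually disjoint sets of variables and put $\varphi=\sum_j2^{-j}\Delta_j$. By \eqref{choice} the series $\sum_j2^{-j}\Gamma_{\Delta_j}$ converges in $S_p$ for every $p>4$. If $\psi$ were a bounded symbol of $\Gamma_\varphi$, then for all $j$
\[
2^{-j}=\langle\Delta_j,\varphi\rangle=\int_{\T^\infty}\Delta_j\overline\psi\,dm\le4^{-j}\|\psi\|_\infty\,,
\]
which is impossible.
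\end{proof}

\subsection{Tools}

The first lemma exhibits the $S_4$-norm of a Hankel matrix as an ordinary $L_4$-norm. Integral formulas for Schatten norms of Hankel operators in one variable were found by Janson, Upmeier and Wallst\'en \cite{JUW94}. The version we need comes from counting $2\times2$ tables with given margins.

\begin{lemma}\label{fourth}
If $\varphi$ is holomorphic in a neighbourhood of $\overline{\D}^n$, then
\[
\|\Gamma_\varphi\|_{S_4}^4=\sum_{\gamma\in\N_0^n}\|S^{*\gamma}\varphi\|_4^4\,.
\]
\end{lemma}

\begin{proof}
The coefficients $c_\alpha$ decay geometrically, so all sums below converge absolutely. The left side equals
\[
\operatorname{tr}\big(\Gamma_\varphi\Gamma_\varphi^*\Gamma_\varphi\Gamma_\varphi^*\big)
=\sum_{\mathbf i,\mathbf j,\mathbf k,\mathbf l\in\N_0^n}c_{\mathbf i+\mathbf j}\,c_{\mathbf k+\mathbf l}\,\overline{c_{\mathbf j+\mathbf k}\,c_{\mathbf l+\mathbf i}}\,.
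\]
The system $\mathbf i+\mathbf j=\alpha$, $\mathbf k+\mathbf l=\alpha'$, $\mathbf j+\mathbf k=\beta$, $\mathbf l+\mathbf i=\beta'$ is solvable only if $\alpha+\alpha'=\beta+\beta'$. In that case a solution is determined by $\mathbf j$, whose $t$th coordinate can be any integer between $\max(0,\beta_t-\alpha'_t)$ and $\min(\alpha_t,\beta_t)$. There are $1+\min(\alpha_t,\alpha_t',\beta_t,\beta_t')$ such integers. So the number of solutions is the number of $\gamma\in\N_0^n$ lying below each of $\alpha,\alpha',\beta,\beta'$. This number is also the coefficient of $c_\alpha c_{\alpha'}\overline{c_\beta c_{\beta'}}$ on the right side.
\end{proof}

Next we collect some facts in one variable. Let $\Oc$ be the space of functions holomorphic in a neighbourhood of $\overline\D$, and let $dA$ be normalized area measure on $\D$. For $u=\sum u_kw^k\in\Oc$ put
\[
\|u\|_A^2=\int_\D|u|^2\,dA=\sum_k\frac{|u_k|^2}{k+1}\,.
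\]
We use three classical results.
\begin{itemize}
\item Carleman's inequality \cite{Ca21,Vu03}: $\|u\|_A\le\|u\|_1$.
\item Nehari's theorem \cite{Ne57}: $|\langle u,v\rangle|\le\|u\|_1\|\Gamma_v\|$ for $u\in\Oc$ and bounded $\Gamma_v$.
\item The theorem of Adamjan, Arov and Kre\u{\i}n \cite{AAK71}, \cite[Chapter~4]{Pe03}: if $\Gamma_v$ is compact with singular values $s_0\ge s_1\ge\cdots$, then for every $N$ there is a Hankel matrix $\Gamma_{v'}$ of rank at most $N$ with $\|\Gamma_v-\Gamma_{v'}\|=s_N$.
\end{itemize}

\begin{lemma}\label{split}
For $u,v\in\Oc$ and $N\in\N$
\[
|\langle u,v\rangle|\le\big(N^{-1/4}\|u\|_1+2N^{1/2}\|u\|_A\big)\,\|\Gamma_v\|_{S_4}\,.
\]
\end{lemma}

\begin{proof}
Take $v'$ as in the last result. Then $\|\Gamma_{v-v'}\|=s_N\le N^{-1/4}\|\Gamma_v\|_{S_4}$ and
\[
\Big(\sum_k(k+1)|v'_k|^2\Big)^{1/2}=\|\Gamma_{v'}\|_{S_2}\le N^{1/2}\|\Gamma_{v'}\|\le2N^{1/2}\|\Gamma_v\|_{S_4}\,.
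\]
Apply Nehari's theorem to $\langle u,v-v'\rangle$ and the Cauchy--Schwarz inequality to $\langle u,v'\rangle$.
\end{proof}

For $a\in\D$ we write
\[
\phi_a(w)=\frac{w-a}{1-\bar aw}\,,\qquad P_a(w)=\frac{1-|a|^2}{|1-\bar aw|^2}\,.
\]
On $\T$ these are related by
\begin{equation}\label{poisson}
P_a(w)=|\phi_a'(w)|=w\,\phi_a'(w)\,\overline{\phi_a(w)}\,.
\end{equation}
The following centering lemma is well known \cite{He70,DE86}. We include its short proof.

\begin{lemma}\label{center}
Let $\rho\ge0$ be a continuous function on $\T$ which is not identically zero. Then there is an automorphism $\phi$ of $\D$ with
\[
\int_\T w\,\rho(\phi(w))\,|\phi'(w)|\,dm(w)=0\,.
\]
\end{lemma}

\begin{proof}
Since $\rho$ is bounded, so is $a\mapsto\int\rho(w)\log|1-\bar aw|\,dm(w)$. Hence $\int\rho\log P_a\,dm$ tends to $-\infty$ as $|a|\to1$, and it attains its maximum at some $a\in\D$. From $\partial_{\bar a}\log P_a(w)=\phi_a(w)/(1-|a|^2)$ we get $\int\rho\,\phi_a\,dm=0$ at this point. Take $\phi=\phi_a^{-1}$ and change variables.
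\end{proof}

\subsection{Proof of Theorem~\ref{onevar}}

Fix $X$, $Y$ and $B$, and let $\Oc(X)$ and $\Oc(Y)$ be the vector-valued versions of $\Oc$. Choose a basis of $X$, with coordinate functionals $\xi_1,\ldots,\xi_d$. There are linear functionals $\eta_1,\ldots,\eta_d$ on $Y$ with $B(x,y)=\sum_i\xi_i(x)\overline{\eta_i(y)}$. For $f\in\Oc(X)$ and $b\in\Oc(Y)$ define
\begin{gather*}
\|f\|_1=\int_\T\|f\|\,dm\,,\qquad A(f)=\sum_{i=1}^d\|\xi_i\circ f\|_A^2\,,\qquad W(b)=\sum_{j\ge1}\int_\T\|S^{*j}b\|^4\,dm\,,\\
K(f,b)=\frac1{2\pi i}\int_\T B(f(w),b(w))\,dw=\sum_{k\ge0}B(f_k,b_{k+1})\,.
\end{gather*}
Neither $W$ nor $K$ depends on $b(0)$. Finally, let
\[
\nu(f)=\sup\big\{|K(f,b)|\;\big|\;b\in\Oc(Y),\ W(b)\le1\big\}\,.
\]
Taking $b=wg$ shows that Theorem~\ref{onevar} follows from
\begin{equation}\label{goal}
\nu(f)\le\|f\|_1\qquad\text{for all }f\in\Oc(X)\,.
\end{equation}

The strategy is to look at an $f$ which is almost extremal for \eqref{goal} and to show that it is almost constant. We need three lemmas. The first contains crude bounds, whose constants will disappear in the end.

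\begin{lemma}\label{crude}
There is a constant $c$, depending only on the data fixed above, such that for all $f\in\Oc(X)$ and $N\in\N$
\begin{gather}
A(f)\le c\|f\|_1^2\,,\qquad \nu(f)\le c\|f\|_1\,,\label{crude1}\\
\nu(f)\le\big(1+cN^{-1/4}\big)\|f\|_1+cN^{1/2}A\big(f-f(0)\big)^{1/2}\,.\label{crude2}
\end{gather}
In particular, $\nu$ is a seminorm.
\end{lemma}

\begin{proof}
The first estimate is Carleman's inequality in each coordinate. Let $W(b)\le1$ and $g=S^*b$. Then $K(f,b)=\sum_i\langle\xi_i\circ f,\eta_i\circ g\rangle$, and Lemma~\ref{fourth} gives $\|\Gamma_{\eta_i\circ g}\|_{S_4}\le\|\eta_i\|$. So the second estimate follows from Nehari's theorem. For the third, write
\[
K(f,b)=B\big(f(0),g(0)\big)+K\big(f-f(0),b\big)\,.
\]
The first term has modulus at most $\|f\|_1$, because $\|f(0)\|\le\|f\|_1$ and $\|g(0)\|^4\le\int\|g\|^4dm\le1$. To the second we apply Lemma~\ref{split} in each coordinate, using $\|f-f(0)\|_1\le2\|f\|_1$.
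\end{proof}

The next lemma is the only place where we use that $Y$ is a subspace of $L_4$.

\begin{lemma}\label{invariance}
Let $\phi$ be an automorphism of $\D$. Then $W(b\circ\phi)=W(b)$ for all $b\in\Oc(Y)$, and the quantities $\|f\|_1$, $A(f)$ and $\nu(f)$ do not change when $f$ is replaced by $(f\circ\phi)\phi'$.
\end{lemma}

\begin{proof}
Suppose first that $b$ is scalar-valued. By Lemma~\ref{fourth}, $W(b)$ is the fourth power of the $S_4$-norm of the matrix $(b_{j+k+1})_{j,k\ge0}$. Up to complex conjugation this is the matrix of the bilinear form
\[
\Phi_b(u,v)=\frac1{2\pi i}\int_\T u(w)v(w)\overline{b(w)}\,dw
\]
on $H_2(\T)$. The operator $Uu=(u\circ\phi)\sqrt{\phi'}$ is unitary on $H_2(\T)$, and a change of variables gives $\Phi_{b\circ\phi}(Uu,Uv)=\Phi_b(u,v)$. So the two forms have the same singular values, and $W(b\circ\phi)=W(b)$.

In general, write $b=\sum_ib^{(i)}y_i$ with $b^{(i)}\in\Oc$ and a basis $(y_i)$ of $Y\subset L_4(\mu)$. For each point $\omega$ of the measure space put $b_\omega=\sum_iy_i(\omega)b^{(i)}\in\Oc$. By Tonelli's theorem $W(b)=\int W(b_\omega)\,d\mu(\omega)$, and the scalar case applies.

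The invariance of $\|f\|_1$ and $A(f)$, and the identity $K((f\circ\phi)\phi',b\circ\phi)=K(f,b)$, are changes of variables. Together with the invariance of $W$, this identity gives the invariance of $\nu$.
\end{proof}

We now tilt $f$ towards a point $a\in\D$ by putting
\[
f^a=\phi_a'\,f\,.
\]
For fixed $0<r\le1/4$, the symbol $\E$ denotes the average over the circle $|a|=r$.

\begin{lemma}\label{mean}
For every $f\in\Oc(X)$
\begin{align}
\E\,\nu(f^a)^{4/3}&\ge\nu(f)^{4/3}\,,\label{mean1}\\
\E\,A(f^a)&\ge(1-8r^4)A(f)+\tfrac23r^2A\big(f-f(0)\big)\,.\label{mean2}
\end{align}
\end{lemma}

\begin{proof}
The definition of $W$ gives $W(wg)=W(g)+\int\|g\|^4dm$ for every $g\in\Oc(Y)$. We apply this to $g\circ\phi_a^{-1}$ and use Lemma~\ref{invariance} and \eqref{poisson}. The result is
\begin{equation}\label{harmonic}
W(\phi_ag)=W(g)+\int_\T\|g\|^4P_a\,dm\,.
\end{equation}
Again by \eqref{poisson},
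\[
K(f^a,\phi_ag)=\int_\T B(f,g)\,P_a\,dm\,.
\]
Both expressions are harmonic in $a$, so $\E\,W(\phi_ag)=W(wg)$ and $\E\,K(f^a,\phi_ag)=K(f,wg)$. H\"older's inequality now yields
\[
|K(f,wg)|\le\E\big[\nu(f^a)\,W(\phi_ag)^{1/4}\big]\le\big(\E\,\nu(f^a)^{4/3}\big)^{3/4}\,W(wg)^{1/4}\,.
\]
Every $b\in\Oc(Y)$ is of the form $wg$ up to a constant, and \eqref{mean1} follows.

For $w\in\D$ we have
\begin{align*}
\E\,|\phi_a'(w)|^2&=(1-r^2)^2\sum_{k\ge0}(k+1)^2r^{2k}|w|^{2k}\\
&\ge(1-2r^2)(1+4r^2|w|^2)\ge1-8r^4+2r^2(2|w|^2-1)\,,
\end{align*}
while every $u\in\Oc$ satisfies
\[
\int_\D|u|^2(2|w|^2-1)\,dA=\sum_{k\ge1}\frac k{k+2}\,\frac{|u_k|^2}{k+1}\ge\frac13\|u-u(0)\|_A^2\,.
\]
Taking $u=\xi_i\circ f$ and summing over $i$ gives \eqref{mean2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{onevar}]
Fix $0<\varepsilon<1$, and for $0\ne f\in\Oc(X)$ put
\[
J(f)=\frac{\nu(f)^{4/3}}{\|f\|_1^{4/3}}+\varepsilon\,\frac{A(f)}{\|f\|_1^2}\,.
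\]
By \eqref{crude1} the supremum $J_*$ of $J$ is finite. Let $0<r\le1/4$, and choose $f$ with $J(f)\ge J_*-r^3$. By homogeneity and by Lemmas~\ref{center} and~\ref{invariance} we may assume that
\begin{equation}\label{normal}
\|f\|_1=1\qquad\text{and}\qquad\int_\T w\,\|f(w)\|\,dm(w)=0\,.
\end{equation}
In what follows the implied constants depend only on the constant $c$ of Lemma~\ref{crude}.

Let $|a|=r$. By \eqref{poisson} and \eqref{normal},
\[
\|f^a\|_1=\int_\T\|f\|P_a\,dm=1+h(a)\,,\qquad h(a)=2\re\sum_{k\ge2}\bar a^k\int_\T w^k\|f(w)\|\,dm(w)\,.
\]
The term with $k=1$ is absent because of the centering. Thus $|h(a)|\le3r^2$ and $\E\,h=0$, and
\[
\|f^a\|_1^{-4/3}=1-\tfrac43h(a)+O(r^4)\,,\qquad\|f^a\|_1^{-2}=1-2h(a)+O(r^4)\,.
\]
On the other hand, $\|f^a-f\|_1\le\sup_\T|\phi_a'-1|=O(r)$. Since $\nu$ and $A^{1/2}$ are seminorms satisfying \eqref{crude1}, it follows that
\[
\nu(f^a)^{4/3}=\nu(f)^{4/3}+O(r)\,,\qquad A(f^a)=A(f)+O(r)\,.
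\]
Together with $\E\,h=0$ this shows that $\E[h(a)\nu(f^a)^{4/3}]$ and $\E[h(a)A(f^a)]$ are $O(r^3)$. Using Lemma~\ref{mean} we obtain
\begin{align*}
J(f)+r^3\ge J_*\ge\E\,J(f^a)&=\E\,\nu(f^a)^{4/3}+\varepsilon\,\E\,A(f^a)+O(r^3)\\
&\ge J(f)+\tfrac23\varepsilon r^2A\big(f-f(0)\big)-O(r^3)\,.
\end{align*}
Therefore $A(f-f(0))=O(r/\varepsilon)$. Inserting this into \eqref{crude2} gives, for every $N$,
\[
J_*\le r^3+\nu(f)^{4/3}+\varepsilon A(f)\le r^3+\Big(1+cN^{-1/4}+O\big(\sqrt{Nr/\varepsilon}\,\big)\Big)^{4/3}+c\varepsilon\,.
\]
The number $J_*$ depends neither on $r$ nor on $N$. Letting first $r\to0$ and then $N\to\infty$, we get $J_*\le1+c\varepsilon$. In particular, $\nu(f)^{4/3}\le(1+c\varepsilon)\|f\|_1^{4/3}$ for all $f\in\Oc(X)$. Since $\varepsilon$ is arbitrary, \eqref{goal} follows.
\end{proof}

\subsection{Proof of Theorem~\ref{main}--(1)}

We first prove \eqref{mainineq} for polynomials $f$ and $\varphi$ in $n$ variables, by induction on $n$. The case $n=0$ is trivial. For $n\ge1$ we separate the last variable and write
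\[
f=\sum_kf_kz_n^k\,,\qquad\varphi=\sum_k\varphi_kz_n^k\,,
\]
where the $f_k$ and $\varphi_k$ are polynomials in $z_1,\ldots,z_{n-1}$. Let $X$ be the span of the $f_k$ with the norm of $L_1(\T^{n-1})$, and let $Y$ be the span of the $\varphi_k$ with the norm $\|y\|=\|\Gamma_y\|_{S_4}$. By Lemma~\ref{fourth}, the map $y\mapsto(S^{*\gamma}y)_\gamma$ embeds $Y$ isometrically into $L_4(\N_0^{n-1}\times\T^{n-1})$, where $\N_0^{n-1}$ carries counting measure. By the induction hypothesis $B(x,y)=\langle x,y\rangle$ has norm at most $1$ on $X\times Y$. So Theorem~\ref{onevar} and Lemma~\ref{fourth} give
\[
|\langle f,\varphi\rangle|\le\|f\|_1\Big(\sum_{j\ge0}\;\sum_{\gamma\in\N_0^{n-1}}\|S^{*(\gamma,j)}\varphi\|_4^4\Big)^{1/4}=\|f\|_1\,\|\Gamma_\varphi\|_{S_4}\,.
\]

Now let $\varphi=\sum c_\alpha z^\alpha$ be any power series with $\Gamma_\varphi\in S_4$, and put
\[
\varphi^{[n]}=\sum_{\alpha\in\N_0^n}\Big(1-\frac1n\Big)^{|\alpha|}c_\alpha z^\alpha\,,\qquad n\ge2\,.
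\]
Then $\Gamma_{\varphi^{[n]}}=R_n\Gamma_\varphi R_n$, where the $R_n$ are diagonal contractions which tend strongly to the identity. Hence $\Gamma_{\varphi^{[n]}}\to\Gamma_\varphi$ in $S_4$. The $c_\alpha$ are bounded, so for fixed $n$ the Hankel matrices of the Taylor polynomials of $\varphi^{[n]}$ converge to $\Gamma_{\varphi^{[n]}}$ even in $S_2$. Thus $\Gamma_\varphi$ is a limit in $S_4$ of Hankel matrices of polynomials, and \eqref{mainineq} passes to the limit.

By the Hahn--Banach theorem there is $\psi\in L_\infty(\T^\infty)$ with $\|\psi\|_\infty\le\|\Gamma_\varphi\|_{S_4}$ and $\langle f,\varphi\rangle=\int f\overline\psi\,dm$ for all polynomials $f$. This is the required bounded symbol.

It remains to find a continuous one. If $\varphi\neq0$ is a polynomial in $n$ variables, the same argument gives a symbol $\psi\in L_\infty(\T^n)$ with $\|\psi\|_\infty\le\|\Gamma_\varphi\|_{S_4}$. For a Fej\'er kernel $F$ on $\T^n$ of sufficiently high order, $\psi*F+\varphi-\varphi*F$ is then a continuous symbol of norm at most $2\|\Gamma_\varphi\|_{S_4}$. In general, by the approximation above, $\Gamma_\varphi$ is the sum of a series of Hankel matrices of polynomials which converges absolutely in $S_4$. The corresponding series of continuous symbols converges uniformly on $\T^\infty$ to a symbol of $\Gamma_\varphi$.\qed

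\begin{remark}
The number $4$ arises in the two halves of the proof for apparently independent reasons. On the positive side it comes from the harmonicity of \eqref{harmonic}. On the negative side it is the exponent at which all terms of \eqref{detS} are equal. At this exponent $\|\Gamma_{\Delta_{N,L}}\|_{S_4}=(N+1)^{1/4}$, whereas $\|\Gamma_{\Delta_{N,L}}\|_{S_2}=2^{N/2}$. So \eqref{mainineq} can be exponentially stronger than \eqref{dual}.
\end{remark}

\section{Multipliers and factorization of $\boldsymbol{\Hc_1}$-Dirichlet series}

We return to Dirichlet series by means of \eqref{bohr}. Theorem~\ref{main}, Lemma~\ref{fourth} and the density of the Dirichlet polynomials in $\Hc_1$ show that for every $D=\sum a_nn^{-s}\in\Hc_1$ and every finitely supported sequence $b$
\begin{equation}\label{dirichlet}
\Big|\sum_na_nb_n\Big|\le\|D\|_{\Hc_1}\|M(b)\|_{S_4}
=\|D\|_{\Hc_1}\Big(\sum_{k\ge1}\Big\|\sum_nb_{kn}n^{-s}\Big\|_{\Hc_4}^4\Big)^{1/4}.
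\end{equation}

\subsection{Main results}

Following \cite{BDFMS}, we call $b$ an $\ell_1$-multiplier for $\Hc_1$ if $\sum_n|a_nb_n|<\infty$ for all $\sum a_nn^{-s}\in\Hc_1$. We write $|b|$ for the sequence $(|b_n|)$.

\begin{theorem}\label{mult}\
\begin{enumerate}
\item[(1)] If $M(|b|)\in S_4$, then $b$ is an $\ell_1$-multiplier for $\Hc_1$, and for every $D=\sum a_nn^{-s}\in\Hc_1$
\[
\sum_n|a_nb_n|\le\|D\|_{\Hc_1}\,\|M(|b|)\|_{S_4}\,.
\]
There is a nonnegative sequence $b$ which is not an $\ell_1$-multiplier for $\Hc_1$, although $M(b)\in S_p$ for all $p>4$.
\item[(2)] Every $D\in\Hc_1$ has a coefficientwise convergent expansion
\[
D=\sum_i\lambda_i\,U_iV_i\qquad\text{with}\qquad\Big(\sum_i|\lambda_i|^{4/3}\Big)^{3/4}\le\|D\|_{\Hc_1}\,,
\]
where $(U_i)$ and $(V_i)$ are orthonormal families in $\Hc_2$. If $1\le q<4/3$, then some $D\in\Hc_1$ has no such expansion with $(\lambda_i)\in\ell_q$.
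\end{enumerate}
\end{theorem}

\begin{proof}
(1) Given $x$, choose $b'$ supported on $[1,x]$ with $|b'_n|\le|b_n|$ and $a_nb_n'=|a_nb_n|$ for $n\le x$. Expanding the trace as in the proof of Lemma~\ref{fourth} shows that $\|M(b')\|_{S_4}\le\|M(|b|)\|_{S_4}$. Apply \eqref{dirichlet} to $b'$ and let $x\to\infty$.

For the example, let $\Delta_j$ be as in \eqref{choice}, let $\Pi_j$ be the permanent in the same variables, and let $b$ correspond to $\sum_j2^{-j}\Pi_j$. By \eqref{detS} we have $M(b)\in S_p$ for all $p>4$. If $b$ were an $\ell_1$-multiplier, the closed graph theorem would give a constant $C$ with $\sum|a_n|b_n\le C\|D\|_{\Hc_1}$ for all $D$. Testing on $\Delta_j$ gives $2^{-j}\le C4^{-j}$ for all $j$, a contradiction.

(2) By \eqref{dirichlet}, the functional $M(b)\mapsto\sum a_nb_n$, defined for finitely supported $b$, extends to $S_4$ with norm at most $\|D\|_{\Hc_1}$. Hence there is a matrix $T=(T_{j,k})\in S_{4/3}$ with $\|T\|_{S_{4/3}}\le\|D\|_{\Hc_1}$ and
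\begin{equation}\label{lift}
a_n=\sum_{jk=n}T_{j,k}\qquad\text{for all }n\,.
\end{equation}
The Schmidt decomposition of $T$ gives the expansion.

Conversely, an expansion with $(\lambda_i)\in\ell_q$ yields $T\in S_q$ satisfying \eqref{lift}. Then $|\sum a_nb_n|\le\|T\|_{S_q}\|M(b)\|_{S_{q'}}$ for finitely supported $b$, where $q'$ is the conjugate exponent. If this were possible for every $D\in\Hc_1$, the uniform boundedness principle would give $|\langle f,\varphi\rangle|\le C\|f\|_1\|\Gamma_\varphi\|_{S_{q'}}$ for all polynomials $f$ and $\varphi$. For $q'>4$ this fails when $f=\varphi=\Delta_j$ and $j$ is large, by \eqref{choice}.
\end{proof}

\subsection{Helson's inequality revisited}

We finish by indicating how some earlier results fit into this picture.

\begin{itemize}
\item Since $\|\cdot\|_{S_4}\le\|\cdot\|_{S_2}$, inequality \eqref{dirichlet} contains \eqref{dual} and hence \eqref{helson}. Theorem~\ref{mult}--(2) with the exponent $2$ in place of $4/3$ is a reformulation of \eqref{helson}, and its failure for the exponent $1$ is the theorem of \cite{OS12}.

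\item If $b$ is completely multiplicative, with $|b_{\mathfrak p_j}|<1$ for all $j$ and $(b_{\mathfrak p_j})\in\ell_2$, then $M(|b|)$ has rank one and norm $\prod_j(1-|b_{\mathfrak p_j}|^2)^{-1}$. These are exactly the completely multiplicative $\ell_1$-multipliers for $\Hc_1$, by \cite[Theorem~4.2]{BDFMS}. Theorem~\ref{mult}--(1) extends the sufficiency part of that result from rank one to $S_4$, and shows that no larger Schatten class will do.

\item Suppose that $M(b)$ is bounded and that $d(n)\le\delta$ whenever $b_n\ne0$. As $b$ is the first row of $M(b)$,
\[
\|M(b)\|_{S_4}^4\le\|M(b)\|^2\sum_nd(n)|b_n|^2\le\delta\,\|M(b)\|^4\,.
\]
So $M(b)$ has a symbol of norm at most $\delta^{1/4}\|M(b)\|$, where \eqref{dual} gives $\delta^{1/2}\|M(b)\|$. In particular, Nehari's theorem holds for polynomials of degree at most $k$ in any number of variables with constant $2^{k/4}$.

\item Bondarenko, Brevig, Saksman and Seip \cite{BBSS19} observed that for multiplicative or almost multiplicative coefficients the dual of $\Hc_1$ behaves like $\Hc_4$, an instance of what they call contractive symmetry. Inequality \eqref{dirichlet} is a form of this principle which holds for all coefficients. The terms with $k>1$ cannot simply be dropped, since already in one variable $H_4(\T)$ is not contained in the dual of $H_1(\T)$.
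\end{itemize}

\end{document}
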